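\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Per}{\operatorname{Per}}

\title[Periodic points and equal dynamical degrees]{Periodic points of rational surface maps with equal dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective surface in characteristic zero whose two dynamical degrees are equal to $\la>1$. We prove that every nonempty Zariski open set contains the orbits of $(2+o(1))\la^n$ isolated points of period $n$, counted with multiplicity, unless $f$ is numerically fibered or has an absorbing curve. This extends the Zariski density of non-critical periodic points beyond cohomologically hyperbolic maps.
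\end{abstract}

\maketitle

\section{Introduction}

Xie \cite{Xie15} determined which birational self-maps of projective surfaces have a Zariski dense set of non-critical periodic points. The central case of his classification says that density holds whenever the first dynamical degree exceeds one. In this article we extend that statement to non-invertible maps, in the range where their two dynamical degrees coincide.

We begin with the notions needed to state the result. Let $X$ be a smooth projective surface, $L$ a very ample divisor and $f:X\dashrightarrow X$ a dominant rational map. Set $\la_1(f)=\lim (f^{n*}L\cdot L)^{1/n}$, and let $\la_2(f)$ be the topological degree. A \emph{periodic orbit} is a cycle of points at which $f$ is regular.

Suppose that $\la_1(f)=\la_2(f)=\la>1$. By \cite{BFJ}, the operators $f^*$ and $f_*$ on the Picard--Manin space have nef eigenclasses $\theta^*$ and $\theta_*$ for the eigenvalue $\la$, unique up to scale. We say that $f$ is \emph{numerically fibered} if $\theta^*$ is a Cartier class or $(\theta_*^2)=0$. This is what happens when $f$ preserves a fibration, since the class of a fiber is then proportional to $\theta^*$ or to $\theta_*$. We call an irreducible curve $B\subset X$ \emph{absorbing} if, for some curve $H$, the multiplicity of $B$ in the push-forward $(f^n)_*H$ is not $o(\la^n)$.

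\begin{thm}\label{class}
Let $X$ be a smooth projective surface over an algebraically closed field of characteristic $0$, and let $f:X\dashrightarrow X$ be a dominant rational map with $\la_1(f)>1$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] Every nonempty Zariski open subset of $X$ contains a periodic orbit. In particular, the non-critical periodic points are Zariski dense.
\item[(ii)] $\la_1(f)=\la_2(f)$ and $f$ is numerically fibered.
\item[(iii)] $\la_1(f)=\la_2(f)$ and $f$ has an absorbing curve.
\end{enumerate}
\end{thm}

If $\la_1(f)\neq\la_2(f)$, then $f$ is cohomologically hyperbolic, and (i) is a case of a later theorem of Xie \cite[Theorem 7.1]{Xie24}, which holds in every dimension. The new case is $\la_1(f)=\la_2(f)$, and there we prove more. For an open set $U\subset X$, let $\#\Per_n(f,U)$ be the number of isolated fixed points of $f^n$ that lie on a periodic orbit contained in $U$, counted with multiplicity.

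\begin{thm}\label{count}
Let $X$ and $f$ be as above, with $\la_1(f)=\la_2(f)=\la>1$. Assume that $f$ is not numerically fibered and has no absorbing curve. Then for every nonempty Zariski open set $U\subset X$,
$$\#\Per_n(f,U)\sim 2\la^n .$$
\end{thm}

We do not assume that $f$ has an algebraically stable model. The map may have periodic points of indeterminacy and infinitely many curves of periodic points.

Little was known about maps with equal degrees. Kaschner, P\'erez and Roeder \cite{KPR} found examples with no invariant foliation, and asked how their periodic points behave as the period grows. Diller, Liu and Roeder \cite{DLR} constructed open families with two measures of maximal entropy, one repelling and one of saddle type; this agrees with the factor $2$ above. General upper bounds for isolated periodic points are due to Dinh, Nguyen and Truong \cite{DNT} and to Li \cite{Li}, who also obtained the asymptotic count for birational surface maps. Theorem \ref{count} answers the counting part of the question in \cite{KPR} for the main example of that paper.

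\begin{cor}\label{kpr}
For $\varphi[x:y:z]=[-y^2:x(x-z):-(x+z)(x-z)]$ and every nonempty Zariski open $U\subset\P^2$, we have $\#\Per_n(\varphi,U)\sim2^{n+1}$.
\end{cor}

Some exceptions are unavoidable: $(x,y)\mapsto(x+1,y^2)$ has no periodic orbit in the affine plane. One would like to replace (ii) and (iii) by the single condition that $f$ preserves a fibration. We do not prove this. We do not know whether every numerically fibered map preserves a fibration, and our method does not treat maps with an absorbing curve, such as proper polynomial maps with equal degrees.

Here is the strategy. The proofs in \cite{Fak,Xie15,Xie24} lift isolated periodic points from finite fields. When $\la_1=\la_2$, the degree inequalities that make these points isolated are no longer available. We start instead from the Lefschetz number, which is about $2\la^n$ on a suitable model, and show that the orbits leaving $U$ contribute $o(\la^n)$. The danger is that a few such orbits might have enormous multiplicity.

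The first step shows that a divisor of moderate degree meets only a small part of the fixed scheme of $f^n$. It rests on an equidistribution estimate for images of curves, obtained from the action on the Picard--Manin space \cite{BFJ,Cantat}. The second step constructs a divisor of moderate degree that contains a definite part of every highly multiple fixed point. For this we write $n=a+b$ and view such a point as a tangency between the graphs of $f^a$ and $f^{-b}$. The tangency is detected by an auxiliary polynomial on a jet space, in the spirit of the bounds for tangencies of plane curves in \cite{ESZ}. We prove that the polynomial does not vanish identically by a descent modeled on zero estimates \cite{Phi}, together with a computation of the Galois groupoid of $f$ in the sense of Malgrange (see \cite{CR}).

Section \ref{notation} fixes the notation. Sections \ref{images}, \ref{moving} and \ref{measure} carry out the first step. Section \ref{jets} studies the jets of the iterates. Section \ref{proof} completes the proof of the two theorems, and Section \ref{example} proves Corollary \ref{kpr}.

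\section{Background and Notation}\label{notation}

The hypotheses and the conclusion of Theorem \ref{count} are unaffected by extensions of algebraically closed fields; for absorbing curves this follows by specialization. So we work over $\C$. Throughout, $\la_1(f)=\la_2(f)=\la>1$ and $\deg H=(H\cdot L)$.

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line. They depend only on $X$, $f$, $L$ and, once these are introduced, on a curve $Z$ and an integer $k$.

\subsection{Divisors over $X$}
A \emph{model} is a smooth projective surface with a birational morphism to $X$. We identify a divisor or a class on a model with its pull-backs to higher models. Such classes are called \emph{Cartier}. The push-forward to a lower model is called the \emph{trace}. By the negativity lemma, a nef divisor is at most the pull-back of its trace.

A prime divisor $F$ over $X$ is either a \emph{curve}, by which we mean a curve of $X$, or \emph{exceptional}. For a Cartier class $\alpha$, let $\langle\alpha,F\rangle$ be the intersection number on any model that carries both $\alpha$ and $F$. Thus $F$ enters through its strict transform. We extend this notation linearly in $F$.

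The map $f^t$ sends $F$ to a prime divisor $f^t(F)$, with ramification index $e_t(F)$ and degree $d_t(F)$. We call $F$ a \emph{preimage} of $f^t(F)$. We have $\sum_{f^t(F)=E}e_t(F)d_t(F)=\la^t$. If $H$ is a divisor on a model, then so are $f^{t*}H$ and, by flattening, its norm $f^t_*H$. They satisfy
$$\ord_E(f^t_*H)=\sum_{f^t(F)=E}d_t(F)\ord_FH,$$
\begin{equation}\label{proj}
\begin{split}
\langle f^{t*}\alpha,F\rangle&=d_t(F)\langle\alpha,f^t(F)\rangle,\\
\langle f^t_*\alpha,E\rangle&=\sum_{f^t(F)=E}e_t(F)\langle\alpha,F\rangle .
\end{split}
\end{equation}
Both operations preserve nefness.

\subsection{The Picard--Manin space}
For a point $p$ of $X$, possibly infinitely near, let $E_p$ be the total exceptional divisor of its blowup. The Picard--Manin space consists of the classes $\alpha=\alpha_X+\sum a_pE_p$ with $\alpha_X\in N^1(X)_{\mathbb R}$ and $\sum a_p^2<\infty$. It is a Hilbert space for the norm
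$$\|\alpha\|^2=2(\alpha\cdot L)^2/(L^2)-(\alpha^2).$$
We have $\|\alpha\|\le C\deg\alpha$ if $\alpha$ is nef, or is an effective class on $X$. If $\alpha$ is integral, then $\sum|a_p|\le\|\alpha\|^2$.

The operators $f^*$ and $f_*$ are bounded and adjoint, and $f_*f^*=\la$. Since $\la_1^2>\la_2$, the following applies.

\begin{thm}[{\cite[Theorem 3.5 and Corollary 3.6]{BFJ}}]\label{bfj}
There are nef classes $\theta^*,\theta_*$ with $(\theta^*\cdot\theta_*)=1$ such that
\begin{align*}
f^{t*}\alpha&=\la^t(\alpha\cdot\theta_*)\theta^*+O(\la^{t/2}\|\alpha\|),\\
f^{t}_*\alpha&=\la^t(\alpha\cdot\theta^*)\theta_*+O(\la^{t/2}\|\alpha\|).
\end{align*}
\end{thm}

We normalize so that $\|\theta_*\|<1/2$, and set $m_p=(\theta_*\cdot E_p)\ge0$. The points with $m_p>0$ are the \emph{base points} of $\theta_*$. If $p\in X$ is a base point, then $\langle f^t_*L,E\rangle>0$ for some $t$ and some $E$ centered at $p$. By \eqref{proj},
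\begin{equation}\label{basepts}
\text{$p$ is the center of an iterated image of a curve contracted by $f$.}
\end{equation}

For an exceptional prime $E$, set $W_E=\sum_p\ord_E(E_p)\,E_p$. This is an integral Cartier class. We have $\langle W_E,B\rangle=\ord_EB$ for a curve $B$, and $\langle W_E,E'\rangle=-\delta_{EE'}$ for exceptional $E'$. If $H$ is a divisor on a model with trace $H_X$, then
\begin{equation}\label{ordE}
\ord_EH=\langle W_E,H_X\rangle-(W_E\cdot H).
\end{equation}

\section{Images of curves}\label{images}

Let $\sE$ be the finite set of exceptional primes that $f$ maps to curves. If $f$ has no absorbing curve, then:
\begin{enumerate}
\item[(A1)] no curve $B$ satisfies $f^t(B)=B$ and $d_t(B)=\la^t$ for some $t\ge1$;
\item[(A2)] $\ord_E(f^t_*H)=o(\la^t)$ for all $E\in\sE$ and all effective $H$ on $X$.
\end{enumerate}
In this section we assume only (A1), (A2) and $(\theta_*^2)>0$.

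For a curve $B$, set $TB=d_1(B)f(B)$ if $f(B)$ is a curve, and $TB=0$ otherwise. Extend $T$ linearly. Then $\deg T^tB\le C\la^t\deg B$.

\begin{lem}\label{degree}
If $T^tB\ne0$, then $d_t(B)\le C\la^{(1-c)t}\deg B$.
\end{lem}

\begin{proof}
Since $(\theta_*^2)>0$, Siu's criterion \cite[Theorem 2.2.15]{Laz} gives $l$ such that $f^l_*L-2L$ is big. Hence $\langle f^l_*L,B'\rangle\ge2\deg B'$ for all curves $B'$ outside a finite set $\sN$.

Cut the orbit $B,\dots,f^t(B)$ into blocks of length $l$. Call a block from $B''$ to $B'$ \emph{full} if $d_l(B'')=\la^l$. In that case $B''$ is the only preimage of $B'$ under $f^l$, so $\deg B''=\langle f^l_*L,B'\rangle$ by \eqref{proj}. Thus a full block that ends outside $\sN$ divides the degree by at least $2$. Any block multiplies the degree by at most $C$.

Let $u$ be the number of blocks that are not full. Before the orbit reaches a periodic member of $\sN$, at most $\#\sN$ blocks end in $\sN$. As degrees are at least $1$, this part has length at most $C(1+u+\log\deg B)$. By (A1), the rest has length at most $C(1+u)$. Therefore
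$$d_t(B)/\la^t\le(1-\la^{-l})^u\le C(\deg B)^C\la^{-ct}.$$
The left side is at most $1$, so we may take a $C$-th root of the right side.
\end{proof}

For a class $\alpha$, set
$$\bar\alpha=\alpha-\frac{(\alpha\cdot\theta_*)}{(L\cdot\theta_*)}L,\qquad\text{so that }(\bar\alpha\cdot\theta_*)=0.$$

\begin{lem}\label{spread}
For every integral Cartier class $\alpha$ and every curve $B$,
$$|\langle\bar\alpha,T^tB\rangle|\le C\|\alpha\|^2\la^{(1-c)t}\deg B .$$
\end{lem}

\begin{proof}
Assume $T^tB\neq0$. For $j\le t$, write $r=f^{j*}\bar\alpha=r_X+\sum r_pE_p$. Theorem \ref{bfj} gives $\|r\|\le C\la^{j/2}\|\alpha\|$. Since $f^{j*}\alpha$ and $f^{j*}L$ are integral, $\sum|r_p|\le C\la^{2j}\|\alpha\|^2$.

Let $\mu_p$ be the multiplicities of $B'=f^{t-j}(B)$. The genus formula gives $\sum\mu_p(\mu_p-1)\le C(\deg B')^2$. Writing $\mu_p=(\mu_p-1)+1$ when $\mu_p>0$ and using Cauchy--Schwarz, we get
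$$|\langle r,B'\rangle|\le C\|r\|\deg B'+\sum|r_p| .$$
Multiply by $d_{t-j}(B)$. By \eqref{proj} and Lemma \ref{degree},
$$|\langle\bar\alpha,T^tB\rangle|\le C\|\alpha\|^2\big(\la^{t-j/2}+\la^{2j+(1-c)(t-j)}\big)\deg B .$$
Now take $j=\lfloor ct/4\rfloor$.
\end{proof}

\begin{pro}\label{equi}
Let $H$ be an effective divisor on $X$, and let $H_t$ be the trace of $f^t_*H$ on $X$. For every exceptional prime $E$, every curve $B$ and every integral Cartier class $\alpha$, the three numbers
$$\frac{\ord_E(f^t_*H)}{\|W_E\|^2},\qquad \ord_B(H_t),\qquad\frac{|\langle\bar\alpha,H_t\rangle|}{\|\alpha\|^2}$$
are at most $C\la^{(1-c)t}\deg H$. In particular, $f$ has no absorbing curve on any model.
\end{pro}

\begin{proof}
Set $o_E(t)=\ord_E(f^t_*H)$, and $B_E=d_1(E)f(E)$ for $E\in\sE$. Then $H_{t+1}=TH_t+\sum_{E\in\sE}o_E(t)B_E$, and so
\begin{equation}\label{decomp}
H_t=T^tH+\sum_{s<t}\sum_{E'\in\sE}o_{E'}(s)\,T^{t-s-1}B_{E'} .
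\end{equation}
By \eqref{ordE}, $o_E(t)=\langle\overline W_E,H_t\rangle-(\overline W_E\cdot f^t_*H)$. The last term is $O(\la^{t/2}\|W_E\|\deg H)$. Substituting \eqref{decomp}, we obtain an exact relation
\begin{equation}\label{renewal}
o_E(t)=g_E(t)+\sum_{s<t}\sum_{E'\in\sE}\kappa_{EE'}(t-s)\,o_{E'}(s).
\end{equation}
Here $\kappa$ does not depend on $H$. By Lemma \ref{spread}, both $|\kappa_{EE'}(t)|$ and $|g_E(t)|/\deg H$ are at most $C\|W_E\|^2\la^{(1-c)t}$.

Restrict first to $E\in\sE$, and form the generating series $\hat o(z)=\sum o(t)(z/\la)^t$, and likewise $\hat g$ and $\hat\kappa$. Then $(1-\hat\kappa)\hat o=\hat g$. The series $\hat g$ and $\hat\kappa$ are holomorphic for $|z|<\la^c$, and $\hat\kappa(0)=0$. So $\hat o$ is meromorphic on this disc. By (A2) its coefficients tend to $0$, hence it has no pole with $|z|\le1$.

Choose $1<R<\la^c$ such that $\det(1-\hat\kappa)$ has no zero with $1<|z|\le R$. Then $\hat o$ is holomorphic for $|z|\le R$, and is bounded by $C\deg H$ on $|z|=R$. Cauchy's estimate gives the first bound for $E\in\sE$.

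The first bound for all $E$ now follows from \eqref{renewal}. The other two follow from \eqref{decomp} and Lemmas \ref{degree} and \ref{spread}.
\end{proof}

\begin{lem}\label{wander}
Assume in addition that $\theta^*$ is not Cartier.
\begin{enumerate}
\item[(i)] In a family of irreducible curves that covers $X$, the images of a very general member have unbounded degree.
\item[(ii)] There is a prime divisor $F_0$ whose images include infinitely many curves and whose preimages are all exceptional.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Blow up the base points of the family. A very general member $B$ then has a nef Cartier class $\gamma$, and $(f^{t*}L\cdot\gamma)=\deg T^tB$ for all $t$. If $\deg f^t(B)$ is bounded, this is $o(\la^t)$ by Lemma \ref{degree}. So $(\theta^*\cdot\gamma)=0$, and $\theta^*$ is proportional to $\gamma$ by the Hodge index theorem. This is a contradiction.

(ii) Call a prime divisor \emph{wandering} if its images include infinitely many curves. Choose $p$ with $(\theta^*\cdot E_p)>0$, and a curve $H\ge E_p$. The trace of $f^t_*E_p$ has degree at least $c\la^t$ for large $t$, and it is bounded by the double sum in \eqref{decomp}. Since $\sum_s o_E(s)\la^{-s}$ converges, some $E\in\sE$ has $\deg T^tB_E\ne o(\la^t)$. By Lemma \ref{degree}, $E$ is wandering.

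The same argument applies on every model, so there are infinitely many exceptional wandering primes. If one of them has a curve among its preimages, then it lies on the orbit of a curve contracted by $f$, before that orbit first returns to a curve. Only finitely many primes have this property.
\end{proof}

From now until the end of Section \ref{proof}, $f$ satisfies the hypotheses of Theorem \ref{count}. By Lemma \ref{wander}(i), $f$ preserves no fibration. The surface $X$ is not of general type, because $\la>1$. It is not birational to an abelian surface, because $f$ would be regular there and $\theta^*$ would be Cartier. By the classification of surfaces, $X$ is birational to $\P^2$, a K3 surface or an Enriques surface. In particular $H^1(X,\C)=0$.

\section{Moving targets}\label{moving}

\subsection{The models $X_\eta$}
Since $\theta_*$ is nef, the numbers $m_p$ satisfy the proximity inequalities. For $0<\eta\le1/2$, let $X_\eta$ be the model obtained by blowing up all $p$ with $m_p\ge\eta$. There are at most $\eta^{-2}$ such points, and $X_{1/2}=X$. No constant below depends on $\eta$.

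If $E$ is an exceptional curve of $X_\eta$, the proximity inequalities give $m_p\ge\eta\ord_E(E_p)$ for all $p$. Hence $\|W_E\|\le1/\eta$. By Nakai's criterion, $A=rL-\sum_EW_E$ is ample on $X_\eta$ for some integer $r\le\eta^{-C}$. By Reider's theorem,
$$L_\eta=K_{X_\eta}+4A+L$$
is very ample and $L_\eta-L$ is nef. Moreover $\|L_\eta\|\le\eta^{-C}$. Every curve $B\subset X_\eta$ satisfies
\begin{equation}\label{normB}
\|B\|\le\eta^{-C}(L_\eta\cdot B).
\end{equation}

For $y\in X_\eta$ we have $m_y<\eta$. So Lemma \ref{spread} bounds the multiplicity at $y$ of the image of a curve $B\subset X$:
\begin{equation}\label{fixedtarget}
\langle E_y,T^jB\rangle\le C\big(\eta\la^j+\la^{(1-c)j}\big)\deg B .
\end{equation}

\subsection{The estimate}
We need a similar bound when $y$ moves. We use the following consequence of \cite[Corollaire 2]{EP}. Let $\zeta\subset\P^2$ be a finite scheme of length $d$, and let $\tau$ be the largest integer with $H^1(\mathcal I_\zeta(\tau))\ne0$. If $\tau>3\sqrt d$, then some curve of degree $t<\sqrt d$ contains a subscheme of $\zeta$ of length at least $t(\tau-t+3)$.

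We denote diagonals by $\Delta$.

\begin{lem}\label{mov}
Let $S$ be a smooth projective curve, and let $x:S\to X$ and $y:S\to X_\eta$ be nonconstant. Set $x'=f^j\circ x:S\to X_\eta$. If $x'\ne y$, then
$$\deg(x',y)^*\Delta\le\eta^{-C}\big(\la^{(1-c)j}\deg x^*L+\la^{Cj}\deg y^*L_\eta\big).$$
\end{lem}

\begin{proof}
If $x'$ is constant, the left side is at most $\deg y^*L_\eta$. So assume that it is not.

Let $\pi:Y\to X_\eta$ be the normalization of $X_\eta$ in the field extension given by $f^j$. It is finite and flat of degree $\la^j$, and $\pi=f^j\circ\sigma$ with $\sigma:Y\dashrightarrow X$ birational. Let $K$ be an algebraic closure of $\C(S)$, and view $x$ and $y$ as $K$-points. As they are nonconstant, $\sigma$ is regular along the fiber $Y_y$, and $x$ lifts to $\tilde x:S\to Y$ with $\pi\tilde x=x'$. Since $x'\ne y$, we have $x\notin\sigma(Y_y)$.

\emph{Step 1: a form that separates $x$ from $Y_y$.} All our data, including the base points of $\theta_*$, are defined over a countable algebraically closed field, over which $K$ is isomorphic to $\C$. So Proposition \ref{equi} holds over $K$ with the same constants, and $m_y=0$. Hence for every curve $G\subset X_K$, the trace of $f^j_*G$ on $X_\eta$ has multiplicity at most $\eta^{-C}\la^{(1-c)j}\deg G$ at $y$. This trace is defined near $y$ by the determinant of multiplication by an equation of $\sigma^*G$ on $\pi_*\sO_Y$. So the same number bounds the length of $\sigma^*G\cap Y_y$.

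Take general $\ell_0,\ell_1,\ell_2\in H^0(X,L)$. Let $\zeta\subset\P^2_K$ be the scheme-theoretic image of $Y_y$ under the map they define. Its length is at most $\la^j$, and it does not contain the image of $x$. Since $\sO_\zeta\subset\sO_{Y_y}$, a plane curve of degree $t$ meets $\zeta$ in length at most $\eta^{-C}\la^{(1-c)j}t$. By \cite{EP} and Castelnuovo--Mumford regularity, $\mathcal I_\zeta(s)$ is globally generated for some
$$s\le\eta^{-C}\la^{(1-c)j}.$$
So some form of degree $s$ in the $\ell_i$, with coefficients in $K$, vanishes on $Y_y$ and not at $x$.

\emph{Step 2: the height of such forms.} Let $M$ be the line bundle of the trace of $f^j_*\{\ell_0=0\}$ on $X_\eta$, and let $g$ be the equation of this trace. Then $\|M\|\le C\la^j$ and $g(y)\ne0$, and the sections $\pi^*g\cdot\ell_i/\ell_0$ are regular on $Y$. Let $\mathcal P$ be the space of complex forms of degree $s$. The rule $P\mapsto g^sP/\ell_0^s$ defines a map
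$$\mathcal P\otimes\sO_S\longrightarrow y^*(\pi_*\sO_Y\otimes M^s).$$
Let $\sK$ be its kernel. Its generic fiber consists of the forms that vanish on $Y_y$.

By the vanishing theorem for normal surfaces \cite{Mum}, $\pi_*\omega_Y\otimes L_\eta^3$ is $0$-regular, hence globally generated. By duality, $\pi_*\sO_Y$ is a subbundle of a sum of copies of $K_{X_\eta}\otimes L_\eta^3$. Using \eqref{normB}, we find that the image of our map has degree at most $\eta^{-C}\la^{Cj}\deg y^*L_\eta$. Thus
$$\deg\sK\ge-\eta^{-C}\la^{Cj}\deg y^*L_\eta .$$

\emph{Step 3: evaluation.} By Step 1, evaluation at $x$ is a nonzero map $\sK\to x^*L^s$. Its kernel is a subsheaf of a trivial bundle, so its image has degree at least $\deg\sK$.

Suppose that $(x',y)^*\Delta$ has multiplicity $e$ at a point of $S$. Then $\tilde x$ lies in the fiber of $\pi$ over $y$ to order $e$. So $g(x')^sP(x)/\ell_0(x)^s$ vanishes to order $e$ for every local section $P$ of $\sK$. If $e>\ord g(y)$, then $\ord g(x')=\ord g(y)$. Hence in all cases $\ord P(x)\ge e-s\ord g(y)$. Summing over $S$,
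$$\deg\sK\le s\deg x^*L-\deg(x',y)^*\Delta+s\deg y^*M .$$
This proves the lemma.
\end{proof}

\section{The fixed scheme of $f^n$}\label{measure}

Fix $n\ge1$. On a high enough model, the map $(\mathrm{id},f^n)$ to $X_\eta\times X_\eta$ is regular and pulls the diagonal back to an effective divisor $D_\eta$. We have $D_\eta\le D_{\eta'}$ for $\eta\le\eta'$. The diagonal is cut out by sections of $L_\eta\boxtimes L_\eta$, so
$$N_\eta=L_\eta+f^{n*}L_\eta-D_\eta$$
is nef. The classes $L_\eta$ and $f^{n*}L_\eta$ have the same degree on each component of $D_\eta$.

To a component $F$ of $D_\eta$ we attach the valuation $v=\ord_F/\ord_F(D_\eta)$, with weight $\ord_F(D_\eta)\langle N_\eta,F\rangle$. This defines a positive measure $\nu_\eta$ on a finite set of valuations. For effective $H$,
$$\int\min(v(H),1)\,d\nu_\eta=\big(N_\eta\cdot\min(H,D_\eta)\big).$$
The minimum of two divisors is always taken on a model where the sum of their ideals is invertible.

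\begin{pro}\label{key}
There is a constant $C_0$, depending only on $X,f,L$, with the following property. Let $C_0\log(1/\eta)\le b\le n$, and let $H$ be an effective nef divisor on a model. Set $h=(H\cdot L)+(H\cdot f^{(n-b)*}L)$. Then
$$\big(N_\eta\cdot\min(H,D_\eta)\big)+(D_\eta\cdot H)\le C\eta\la^bh .$$
\end{pro}

\begin{proof}
Write $H=H'+H''$, where $H''$ collects the components contained in $D_\eta$. Then
$$(N_\eta\cdot H'')+(D_\eta\cdot H)=2(L_\eta\cdot H'')+(D_\eta\cdot H').$$
Since $(L_\eta\cdot H)\le\eta^{-C}h$, it remains to bound $(D_\eta\cdot H')$.

The divisor $f^{n-b}_*H$ is nef, so it is at most its trace on $X$, which has degree at most $h$. Thus Proposition \ref{equi} controls $f^t_*H$ for $t\ge n-b$. Let $j\le b$. We sort the components $F$ of $H'$ into three types.

(1) \emph{$f^t(F)$ is exceptional for some $t\in[n-j,n]$.} We use $\langle D_\eta,F\rangle\le\langle L_\eta+f^{n*}L_\eta,F\rangle$, and take the last such $t$. If $t<n$, then $f^t(F)\in\sE$. If $t=n$, then $\langle f^{n*}L_\eta,F\rangle=0$ unless $f^n(F)$ is an exceptional curve of $X_\eta$. By Proposition \ref{equi}, these components contribute at most $\eta^{-C}\la^{j+(1-c)b}h$.

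(2) \emph{$F$ is not of type (1), and its image in $X_\eta$ is a point.} We apply \eqref{fixedtarget} to the curve $f^{n-j}(F)$. Since $(H\cdot f^{(n-j)*}L)\le C\la^{b-j}h$, the contribution is at most $C(\eta+\la^{-cj})\la^bh$.

(3) \emph{$F$ is not of type (1), and its image in $X_\eta$ is a curve.} We apply Lemma \ref{mov} to the normalization of $F$, with $x=f^{n-j}$ and with $y$ the projection to $X_\eta$. The contribution is at most $\eta^{-C}(\la^{b-cj}+\la^{Cj})h$.

Take $j=\lceil C_1\log(1/\eta)\rceil$ with $C_1$ large, and then take $C_0$ large compared with $C_1$.
\end{proof}

\begin{lem}\label{curves}
Both $(L_\eta\cdot D_{1/2})$ and $(f^{n*}L_\eta\cdot D_{1/2})$ are at most $\eta^{-C}\la^{(1-c)n}$.
\end{lem}

\begin{proof}
Let $S\in|L_\eta|$ be general. Apply Lemma \ref{mov} on the model $X_{1/2}=X$, with $y:S\to X$ the projection, $x=f^{n-j}\circ y$, and $j$ a small fixed fraction of $n$. This gives the first bound.

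Let $G$ be the trace of $S$ on $X$, so that $\deg G\le\eta^{-C}$. The model $X_\eta$ is embedded by sections $s_i$ of $\sO_X(G)$, one of which defines $G$. Let $v$ be a divisorial valuation with $v(D_{1/2})>v(G)$. Then $\min v(s_i\circ f^n)=\min v(s_i)\le v(G)$. The minors $s_i\cdot(s_l\circ f^n)-s_l\cdot(s_i\circ f^n)$ have valuation at least $v(D_{1/2})$. It follows that
$$D_{1/2}\le D_\eta+2G .$$

Now consider the trace of $f^n_*D_{1/2}$ on $X_\eta$. Its non-exceptional part has degree $(f^{n*}L\cdot D_{1/2})=(L\cdot D_{1/2})$. An exceptional curve $E$ has coefficient at most
$$(f^{n*}L_\eta\cdot D_\eta)+2\ord_E(f^n_*G)=(L_\eta\cdot D_\eta)+2\ord_E(f^n_*G).$$
So the second bound follows from the first and from Proposition \ref{equi}.
\end{proof}

From now on $n$ is large, and we set
$$\eta=e^{-\sqrt n},\qquad b=\lceil C_0\sqrt n\rceil,\qquad \nu=\nu_\eta .$$
Note that $\eta^{-C}=\la^{o(n)}$ and that $n\eta^c\to0$.

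\begin{pro}\label{mass}
The total mass of $\nu$ and the number $-(D_\eta^2)$ are both $(2+o(1))\la^n$.
\end{pro}

\begin{proof}
The intersection number of the graph of $f^n$ with the diagonal of $X_\eta\times X_\eta$ is $-(D_\eta^2)-(K_{X_\eta}\cdot D_\eta)$, by \cite[Proposition 6.1]{Ful}. The mass of $\nu$ is $-(D_\eta^2)+2(L_\eta\cdot D_\eta)$. By Lemma \ref{curves} and \eqref{normB}, both differ from $-(D_\eta^2)$ by $o(\la^n)$.

By the Lefschetz formula, the intersection number is also $1+\la^n+\operatorname{Tr}(f^{n*}|H^2(X_\eta))$. On the transcendental part of $H^2$, whose rank does not depend on $\eta$, the operator is a Hodge similitude of ratio $\la^n$. Its trace there is $O(\la^{n/2})$. By Theorem \ref{bfj}, its trace on $N^1(X_\eta)$ is
$$\la^n(\theta^*\cdot\theta_{*,X_\eta})+O(\eta^{-2}\la^{n/2}),$$
where $\theta_{*,X_\eta}$ is the trace of $\theta_*$. This class tends to $\theta_*$ as $\eta\to0$.
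\end{proof}

\begin{pro}\label{boundary}
Let $Z$ be an ample effective divisor on $X$. Then
$$\sum_{i=0}^n\int\min(v(f^{i*}Z),1)\,d\nu=o(\la^n).$$
\end{pro}

\begin{proof}
Set $\eta_1=\eta^\epsilon$ and $b_1=\lceil C_0\log(1/\eta_1)\rceil$, where $0<\epsilon<1$ is so small that $\la^{b_1}\le\eta^{-1/2}$. We show that each term is at most $C\eta_1^{1/2}\la^n$.

Suppose that $i>n-b_1$. Let $G$ be the trace of $f^{n-i}_*Z$ on $X$. It is nef of degree at most $C\eta^{-1/2}$, and $f^{i*}Z\le f^{n*}G$. Since $\min(f^{n*}G,D_\eta)=\min(G,D_\eta)$, Proposition \ref{key} applied to $G$ gives the bound $C\eta^{1/2}\la^n$.

Suppose that $i\le n-b_1$. Set $H=f^{i*}Z$ and $G=\min(H,D_{\eta_1})$. The divisors $H-G$ and $D_{\eta_1}-G$ are disjoint. So Proposition \ref{key}, applied with $\eta_1$ and $b_1$, gives
\begin{align*}
-(G^2)&=(H\cdot D_{\eta_1})-(H\cdot G)-(D_{\eta_1}\cdot G)\\
&\le(H\cdot D_{\eta_1})+(N_{\eta_1}\cdot G)\le C\eta_1\la^n .
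\end{align*}
Let $M=L+f^{n*}L$. Then $(M^2)\ge\la^n$, while $(M\cdot G)$ and $(M\cdot D_\eta)$ are $O(\la^{(1-c)n})$ by Lemma \ref{curves}. The intersection form is negative definite on $M^\perp$. Cauchy--Schwarz on this space and Proposition \ref{mass} give $-(D_\eta\cdot G)\le C\eta_1^{1/2}\la^n$. Using Lemma \ref{curves} once more,
$$\big(N_\eta\cdot\min(H,D_\eta)\big)\le(N_\eta\cdot G)\le C\eta_1^{1/2}\la^n .\qedhere$$
\end{proof}

Proposition \ref{boundary} does not yet bound the mass of the orbits that meet $Z$, because $v(f^{i*}Z)$ may be positive but tiny at a fixed point of large multiplicity. The next two sections deal with these points.

\section{Jets of the iterates}\label{jets}

\subsection{Invariant geometric structures}
The use of Jouanolou's theorem in the next proof follows \cite{KPR}.

\begin{lem}\label{structure}
The map $f$ preserves no algebraic web, in particular no foliation, and no rational projective connection.
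\end{lem}

\begin{proof}
Let $F_0$ be given by Lemma \ref{wander}(ii). It is not periodic, so it has infinitely many preimages.

Suppose that $f$ preserves a web. The web splits into foliations on a generically finite cover of $X$. Call a prime divisor \emph{tangent} if all divisors above it are invariant under all these foliations. A prime $F$ is tangent if and only if $f(F)$ is. By Seidenberg's reduction theorem, all but finitely many exceptional primes are tangent. So $F_0$ is tangent, and hence so are infinitely many curves. Distinct branches of a web are transverse outside a curve, so the web is a foliation. By \cite{Jou} it is a fibration, which is impossible.

Suppose that $f$ preserves a rational projective connection. Its curvature is a rational section of $T^*X\otimes K_X$ \cite{Car}. If it were nonzero, its kernel would be an invariant foliation. So the connection is flat. Outside a curve $\Sigma$ it is given by local charts $\delta$ with values in $\P^2$, unique up to $\mathrm{PGL}_3(\C)$, and $\delta\circ f$ is again a chart at general points. Pulling back a basis of $H^0(\P^2,-K_{\P^2})$ gives local sections $\sigma_1,\dots,\sigma_{10}$ of $-K_X$. Their $3$-jets form a horizontal basis for a flat rational connection $\nabla$ on the bundle of $3$-jets of $-K_X$.

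We use the theorem of Kedlaya and Mochizuki \cite{Ked,Moc}. After replacing $X$ by a model, $\Sigma$ has normal crossings and the following holds at every point. Formally, and after ramification, $\nabla$ is a sum of regular connections twisted by exponentials $e^\phi$. Each $\phi$ is zero, or a unit divided by a nonconstant monomial in the local equations of $\Sigma$.

Let $B\not\subset\Sigma$ be a curve that is an image of $F_0$. Let $F$ be an exceptional preimage of $F_0$, with center $p$. Write $f^t(F)=B$ and $e=e_t(F)$. In local coordinates at a general point of $F=\{s=0\}$, we have $f^t(s,w)=(s^e,w)$. The chart $\delta\circ f^t$ is holomorphic there and nonconstant on $F$, so $p\in\Sigma$. The $\sigma_i$ are meromorphic along $F$, so all the $\phi$ at $p$ are zero. Thus $p$ lies off the irregular components of $\Sigma$, and on their complement $\nabla$ has a logarithmic lattice \cite{Del}.

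Fix rational coordinates on $X$, and a curve $H\supset\Sigma$ outside which they are \'etale and give a basis of this lattice. Put $m=\ord_FH\ge1$, and restrict to a general arc $\gamma=\{w=\text{const}\}$. The residue of $\nabla$ on $\gamma$ has eigenvalues $O(m)$. So the matrix of $3$-jets of $\sigma=(\sigma_1,\dots,\sigma_{10})$ and its inverse have poles of order $O(m)$. The tangent vector $\gamma'$ also has order $O(m)$. Hence $(\sigma\circ\gamma)\wedge(\sigma\circ\gamma)'$ has order at most $Cm$.

On the other hand, after renumbering, the ratios $\sigma_i/\sigma_1$ are power series in $s^e$ along $\gamma$. So the same exterior product has order at least $e-1-Cm$. We conclude that $e_t(F)\le C\ord_FH$. Summing over the preimages of $F_0$, we get for large $t$
$$\ord_B(f^t_*H)\ge C^{-1}\sum_F d_t(F)e_t(F)\ge c\la^t .$$
This contradicts Proposition \ref{equi}.
\end{proof}

\subsection{The Galois groupoid}
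By Lemma \ref{wander}(i), no hypersurface of $X\times X$ that dominates both factors is invariant under $f\times f$. Indeed, its fibers over the first factor would form a covering family of curves with images of bounded degree. For the same reason, neither $f$ nor $f\times f$ has a nonconstant invariant rational function.

We recall a basic fact of Picard--Vessiot theory \cite[Sections 1.1--1.2]{vdPS}. Let a dominant rational self-map of a variety have no nonconstant invariant function. Suppose that it lifts to a trivial principal bundle under a linear algebraic group, commuting with the group. Consider the nonempty closed invariant subsets of the bundle whose components dominate the base. Then a \emph{minimal} such subset is generically a principal bundle under a closed subgroup, and it carries no nonconstant invariant rational function. (In \cite{vdPS} the difference field is inversive. One may pass to the inversive closure, because an invariant subset defined over it is a translate of one of its transforms, and so is defined over the original field.)

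Fix $k\ge2$. Let $\G$ be the group of $k$-jets of automorphisms of $(\C^2,0)$, and let $J$ be the variety of invertible $k$-jets from $X$ to $X$. Let $\Phi:J\dashrightarrow J$ be conjugation by the jet of $f$; it covers $f\times f$. A \emph{regular arc} is a $k$-jet of a map $(\C,0)\to X$ with nonzero derivative.

\begin{pro}\label{groupoid}
There are a dense open set $U\subset X$, an integer $m$, and closed subsets $\sG_t\subset J|_{U\times U}$ for $t\ge0$, of dimension $m$ and of bounded degree, with the following properties.
\begin{enumerate}
\item[(i)] $\sG_t$ contains the jets of $f^t$.
\item[(ii)] No proper closed $\Phi$-invariant subset of $\sG_t$ dominates $X\times X$.
\item[(iii)] Let $\sS_t$ be the set of jets in $\sG_t$ that fix some regular arc. Its closure has bounded degree and dimension at most $m-k-2$.
\end{enumerate}
\end{pro}

\begin{proof}
The map $f$ lifts to the principal $\G$-bundle of $k$-frames of $X$. Let $M$ be a minimal subset of this bundle, with group $G\subset\G$. Let $V\subset M\times M$ be a minimal subset for $f\times f$, with group $G'\subset G\times G$. The rule $\chi(vg)=G'g$, for $v\in V$, defines an equivariant map
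$$\chi:M\times M\dashrightarrow G'\backslash(G\times G).$$
It is invariant under $f\times f$, and its fibers are minimal.

The map $\chi\circ(\mathrm{id}\times f)$ is also invariant, so it takes a constant value $G'g_0$ on $V$. By equivariance, $g_0$ normalizes $G'$ and $\chi\circ(\mathrm{id}\times f)=g_0\chi$. Let $G''$ be the closed subgroup generated by $G'$ and $g_0$. The induced map to $G''\backslash(G\times G)$ is invariant under both $\mathrm{id}\times f$ and $f\times\mathrm{id}$. By minimality of $M$ it is constant, so $G''=G\times G$. Hence $G'$ is normal and $\Lambda=(G\times G)/G'$ is commutative. We write $\Lambda$ additively.

Set $\psi=\chi(\xi_0,\cdot)$ for a general $\xi_0\in M$. Then $\psi\circ f=\psi+g_0$, and $\psi$ is equivariant for a homomorphism $\rho:G\to\Lambda$. The map $\chi(\xi,\xi')-\psi(\xi')+\psi(\xi)$ is invariant under $f$ in each variable, so it is constant. In particular $\rho$ is onto. Choose $U$ over which $M$ is a principal bundle and $\psi$ is regular, and put
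$$\sG_t=\{\xi'\circ\xi^{-1}:\ \xi,\xi'\in M|_U,\ \psi(\xi')-\psi(\xi)=tg_0\}.$$
These sets are fibers of a single morphism to $\Lambda$, which gives the bounds on degrees. Properties (i) and (ii) follow from the construction. In suitable frames, the fibers of $\sG_t$ over $U\times U$ are cosets of $G_0=\ker\rho\supset[G,G]$. So $m=4+\dim G_0$.

It remains to show that $G_0$ is large. The Lie algebra of $\G$ is graded by the spaces of homogeneous vector fields of degree $j=1,\dots,k$. Each is the sum of two non-isomorphic irreducible $\mathrm{SL}_2$-modules: the space $\mathfrak h_j$ of divergence-free fields, and the space $\mathfrak r_j$ of multiples of the radial field.

The image of $G$ in $\mathrm{GL}_2$ contains $\mathrm{SL}_2$. Otherwise it would have a finite orbit on $\P^1$, and $M$ would define an invariant web. Next, the graded Lie algebra of $G$ contains $\mathfrak h_2$. Otherwise, by the conjugacy of Levi subgroups, the group of $2$-jets of $G$ would be conjugate into $\mathrm{GL}_2\ltimes\mathfrak r_2$. This is the stabilizer of a point in $\mathrm{PGL}_3$, so $M$ would define an invariant projective connection. Both possibilities are excluded by Lemma \ref{structure}.

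Since $[\mathfrak h_1,\mathfrak h_j]=\mathfrak h_j$ and $[\mathfrak h_2,\mathfrak h_j]=\mathfrak h_{j+1}$, the graded Lie algebra of $G_0$ contains every $\mathfrak h_j$. Evaluation at a nonzero vector maps $\mathfrak h_j$ onto $\C^2$. Hence the $G_0$-orbit of every regular arc at the origin has dimension $2k$. So in a coset of $G_0$, the elements fixing a given regular arc have codimension at least $2k$. Up to reparametrization, such arcs depend on $k$ parameters. A jet in $\sS_t$ also has equal source and target, which imposes two more conditions. This proves (iii).
\end{proof}

\section{Proof of Theorems \ref{class} and \ref{count}}\label{proof}

Recall that $\eta=e^{-\sqrt n}$ and $b=\lceil C_0\sqrt n\rceil$. Set $a=n-b$ and $q=\lfloor\eta^{-1/2}\rfloor$. Fix an integer $k\ge 2$ with $k>4C_0\log\la$, so that $\la^{2b}=o(q^k)$.

Shrink the open set $U$ of Proposition \ref{groupoid} so that it has \'etale coordinates, $f$ is regular and \'etale on it, and its complement is the support of an ample effective divisor $Z$. Set
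$$Z_t=\sum_{i=0}^tf^{i*}Z .$$
Over $U\times U$ we identify $J$ with $U\times U\times\G$. We embed it in an affine space, representing an element of $\G$ by a matrix together with its inverse. The jet of $f^t$ at $x$ is
$$j_xf^t=(x,f^t(x),A_t(x)),\qquad A_t(x)=A_1(f^{t-1}x)\cdots A_1(x).$$
The entries of $A_1^{\pm1}$ are polynomials in $x$ and $f(x)$. So there is a constant $C_2$ such that the coordinates of $j_xf^t$ have polar divisor at most $C_2Z_t$.

\subsection{The auxiliary polynomial}
Let $\mathcal V\subset J$ be the set of jets
$$(x,\ x',\ A_b(x')^{-1}g),$$
where $(x,x,g)\in\sS_n$ and $x',f(x'),\dots,f^b(x')\in U$. If the first $n$ iterates of $x$ lie in $U$ and $j_xf^n\in\sS_n$, then $j_xf^a\in\mathcal V$.

The restriction to $\mathcal V$ of a polynomial of degree at most $q$ lies in the tensor product of $H^0(C_2qZ_b)$ with the space of polynomial functions of degree at most $q$ on $\sS_n$. This product has dimension at most
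$$C(q\la^b)^2q^{m-k-2}=o(q^m).$$
The restrictions of the same polynomials to $\sG_a$ span a space of dimension at least $q^m/m!$. So there is a polynomial $Q$ of degree at most $q$ that vanishes on $\mathcal V$ and not on all of $\sG_a$.

\begin{lem}\label{zero}
For large $n$, the rational function $Q_a(x)=Q(j_xf^a)$ is not zero.
\end{lem}

\begin{proof}
Let $\Gamma\subset\sG_a$ be the closure of the set of jets of $f^a$. It is an irreducible $\Phi$-invariant surface. Suppose that $Q$ vanishes on $\Gamma$, and let $V$ be a component of $\sG_a\cap\{Q=0\}$ containing it.

If $V$ is not invariant, choose a polynomial $P$ of degree at most $\deg V$ that vanishes on $V$ and not on $\Phi(V)$. Then $P\circ\Phi$ vanishes on $\Gamma$. Replace $V$ by a component of $V\cap\{P\circ\Phi=0\}$ containing $\Gamma$. The dimension drops, and the new degree is at most $C(\deg V)^2$. After at most $m$ steps we reach an invariant variety $V$ with $\Gamma\subset V\subsetneq\sG_a$ and $\deg V\le q^C=\la^{o(n)}$.

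The projection of $V$ to $X\times X$ is invariant and contains the graph of $f^a$. It is larger than this graph, whose degree is at least $c\la^a$. We saw in Section \ref{jets} that it cannot be a hypersurface. So $V$ dominates $X\times X$, contrary to Proposition \ref{groupoid}(ii).
\end{proof}

The divisor
$$H=\operatorname{div}(Q_a)+C_2qZ_a$$
is effective and nef, and $(H\cdot L)+(H\cdot f^{a*}L)\le Cqn\la^a$. By Proposition \ref{key},
\begin{equation}\label{smallH}
\int\min(v(H),1)\,d\nu\le Cn\eta^{1/2}\la^n=o(\la^n).
\end{equation}

\subsection{Fixed points of large multiplicity}
For $v$ in the support of $\nu$, let $\mathfrak p$ be the ideal of its center on $X$.

\begin{lem}\label{long}
We have $v(H)\ge c-C\big(v(Z_n)+v(\mathfrak p)\big)$.
\end{lem}

\begin{proof}
Set $\tau=v(Z_n)+v(\mathfrak p)$. We may assume that $\tau$ is smaller than a suitable constant. Write the completion of $\C(X)$ at $v$ as $K=\kappa((u))$ with $\C\subset\kappa$, and put $|\cdot|=e^{-v}$. The \emph{size} $|z|$ of a point $z$ of an affine space is the maximum of $1$ and the absolute values of its coordinates.

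Let $x_0\in U(K)$ be the generic point and $x_i=f^i(x_0)$. Then $\prod_{i\le n}|x_i|\le e^{C\tau}$. Since $v(D_{1/2})\ge1$, we have $\operatorname{dist}(x_0,x_n)\le e^{-1+C\tau}$.

The derivation $\partial=u\,d/du$ satisfies $|\partial z|\le|z|$, with equality when $|z|<1$. Apply the ring homomorphism $\exp(\varepsilon\partial):K\to K[\varepsilon]/(\varepsilon^{k+1})$ to $x_0$. This gives an arc $\gamma$ at $x_0$, of size at most $e^{C\tau}$. Its image under $f^n$ is $\exp(\varepsilon\partial)x_n$, so
$$\operatorname{dist}(f^n\circ\gamma,\gamma)\le e^{-1+C\tau}.$$
Take $z\in\mathfrak p$ with $v(z)=v(\mathfrak p)$. Then $|\partial z|\ge e^{-\tau}$. So some coordinate of $\gamma'(0)$ has absolute value at least $e^{-C\tau}$. We adjoin its inverse as a further coordinate.

Thus $(j_{x_0}f^n,\gamma)$ is a point of size at most $e^{C\tau}$ that satisfies, up to an error $e^{-1+C\tau}$, the equations saying that a jet lies in $\sG_n$ and fixes a regular arc. These equations $P_i$ have complex coefficients and bounded degree. For their zero set $W$ we have the \L ojasiewicz inequality (compare \cite{JKS})
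$$\min\big(1,\operatorname{dist}(z,W(\overline K))\big)^C\le|z|^C\max|P_i(z)| .$$
Indeed, general complex linear projections of the components of $W$ onto hypersurfaces give a polynomial $R$ of bounded degree that vanishes on $W$ and satisfies $|R(z)|\ge\min(1,\operatorname{dist})^{\deg R}$. The effective Nullstellensatz applied to $R$ gives the inequality, as $\C$ is trivially valued.

So there is $(x,x,g)\in\sS_n(\overline K)$ within $e^{-c+C\tau}$ of $j_{x_0}f^n$. Since $f$ is \'etale on $U$, Hensel's lemma gives a backward orbit $x'_n=x,\ x'_{n-1},\dots,x'_a$ close to $x_n,\dots,x_a$. Each step multiplies the distance by at most $(|x_i||x_{i+1}|)^C$, and the product of these factors is at most $e^{C\tau}$. Hence the point $(x,x'_a,A_b(x'_a)^{-1}g)$ of $\mathcal V(\overline K)$ is within $e^{-c+C\tau}$ of $j_{x_0}f^a$. As $Q$ vanishes at this point,
$$|Q_a|\le e^{-c+C\tau}\,|j_{x_0}f^a|^q\le e^{-c+C\tau+C_2q\,v(Z_a)} .$$
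This is the required inequality.
\end{proof}

\subsection{End of the proof}
Let $U_0$ be the open set given in Theorem \ref{count}. By \eqref{basepts}, only finitely many periodic orbits contain a base point of $\theta_*$. We may assume that $U\subset U_0$ and that $U$ misses these orbits.

Call a valuation $v$ in the support of $\nu$ \emph{good} if its center is an isolated fixed point of $f^n$ with orbit in $U$. Every other $v$ is of one of two kinds.

\emph{First kind: $v(Z_n)>0$.} Let $i$ be the first index with $v(f^{i*}Z)>0$. Then $f^i$ is \'etale at the center of $v$, so $v(\mathfrak p)\le v(f^{i*}Z)\le v(Z_n)$.

\emph{Second kind: $v(Z_n)=0$, and the center lies on a curve of fixed points of $f^n$.} At a general point of this curve, the jet of $f^n$ lies in $\sS_n$. So $Q_a$ vanishes on the curve, and $v(\mathfrak p)\le v(H)$.

In both cases Lemma \ref{long} gives
$$\min(v(H),1)+\sum_{i=0}^n\min(v(f^{i*}Z),1)\ge c .$$
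By \eqref{smallH} and Proposition \ref{boundary}, these valuations have mass $o(\la^n)$. By Proposition \ref{mass}, the good valuations have mass $(2+o(1))\la^n$.

Let $x$ be an isolated fixed point of $f^n$ on a periodic orbit, and suppose that $x$ is not a base point of $\theta_*$. Let $D_x$ be the part of $D_\eta$ above $x$. The valuations centered at $x$ have mass $-(D_x^2)$, which is the multiplicity of the fixed point. Hence
$$\#\Per_n(f,U_0)\ge\#\Per_n(f,U)=(2+o(1))\la^n .$$
The same remark bounds $\#\Per_n(f,U_0)$ by the total mass of $\nu$ plus the contribution of finitely many orbits. That contribution is bounded in $n$, by the argument of \cite{SS}. This proves Theorem \ref{count}.

Theorem \ref{class} follows from Theorem \ref{count} when $\la_1=\la_2$, and from \cite[Theorem 7.1]{Xie24} otherwise. \qed

\section{An example}\label{example}

We prove Corollary \ref{kpr}, using the following facts from \cite[Section 3]{KPR}. The map $\varphi$ has $\la_1=\la_2=2$, and its only point of indeterminacy is $p=[1:0:1]$. The only contracted curve is the line $\Lambda=\{x=z\}$. It is sent to the first point of the cycle
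$$q_1=[1:0:0],\quad q_2=[0:1:-1],\quad q_3=[-1:0:1],\quad q_4=[0:1:0].$$
The set $\sE$ has a single element $E$, which is mapped onto the line $B=\{z=-2y\}$. The lines $\{x=0\}$ and $\{y=0\}$ are exchanged, their union contains all iterated preimages of $p$, and
$$\varphi^2[0:1:w]=[0:1:w^2-1].$$

\emph{Condition (A2).} The line $B$ meets $\{xy=0\}$ at $q_1$ and $[0:1:-2]$, whose orbits avoid $p$. So $\deg T^tB=2^t$. Taking degrees in \eqref{decomp} shows that $\sum_s o_E(s)2^{-s}$ converges.

\emph{Condition (A1).} Suppose that it fails, and let $G$ be the sum of the curves in the cycle. Then $\varphi^*G=G+r\Lambda$ on $\P^2$, with $r=\deg G>0$. So $G$ contains $q_1$, and hence $q_3$. It then contains the iterated preimages $[0:1:w]$ of $q_3$ with $w=1,\sqrt2,\sqrt{1+\sqrt2},\dots$. Therefore $G$ contains the line $\{x=0\}$. But $\varphi^2$ has degree $2<4$ on this line, a contradiction.

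\emph{The class $\theta^*$ is not Cartier.} The preimages $F$ of $E$ are infinitely many exceptional primes, and each satisfies $\liminf2^{-t}\langle\varphi^{t*}L,F\rangle>0$. If $\theta^*$ were Cartier, Theorem \ref{bfj} would give $\langle\theta^*,F\rangle>0$ for all of them. This is impossible for a Cartier class.

\emph{We have $(\theta_*^2)>0$.} Otherwise $\varphi^*\theta_*$ is nef and orthogonal to $\theta_*$, hence proportional to it. Moreover $\theta_*$ has a base point in $\P^2$, and by \eqref{basepts} all such points are among the $q_i$. At a point $w\notin\Lambda$ the map $\varphi$ is finite, so $\varphi_*$ sends the space of exceptional classes over $w$ onto the space of those over $\varphi(w)$. Thus $w$ is a base point if and only if $\varphi(w)$ is. Applying this to $q_1,q_2,q_3$ shows that all the $q_i$ are base points. Then so is $[0:1:1]$, which maps to $q_3$. This is a contradiction.

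So $\varphi$ is not numerically fibered. By Proposition \ref{equi} it has no absorbing curve, and Theorem \ref{count} applies. \qed

\end{document}
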